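\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{d{\rm v}}
\newcommand{\db}{\bar\partial}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Bergman kernels and the heat equation]{A heat kernel proof of the
partial $C^0$-estimate for almost K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Jiang, Wang and Zhu that Bergman kernels are
uniformly bounded below along a sequence of almost K\"ahler-Einstein Fano manifolds, or
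of almost K\"ahler-Ricci solitons. The peak section is the holomorphic part of the heat
kernel of the line bundle. The proof uses neither limit spaces nor the Ricci flow, and its
constants are effective. It applies to any polarization, and it also gives the theorem of
Liu and Sz\'ekelyhidi.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a compact connected K\"ahler manifold of complex dimension $n$, and let
$(L,h)$ be a Hermitian holomorphic line bundle whose curvature form is the K\"ahler form
$\omega\in 2\pi c_1(L)$. The Bergman kernel of $L^l$ is the function
\begin{equation}\label{bergman}
\rho_l(x)=\sup\Big\{|s(x)|_h^2:\ s\in H^0(M,L^l),\ \int_M|s|_h^2\,\dv_g\le 1\Big\}.
\end{equation}
It equals $\sum_i|s_i(x)|_h^2$ for any orthonormal basis $\{s_i\}$. A positive lower bound
for some $\rho_l$ which is uniform over a family of manifolds is called a partial
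$C^0$-estimate. On a Fano manifold we take $L=K_M^{-1}$ and write $\rho_l(M,g)$.

Tian introduced this estimate and proved it for K\"ahler-Einstein surfaces \cite{T1}. For
K\"ahler-Einstein Fano manifolds of any dimension it is due to Donaldson-Sun \cite{DS} and
Tian \cite{T2}, and Phong-Song-Sturm treated K\"ahler-Ricci solitons \cite{PSS}. Jiang,
Wang and Zhu \cite{JWZ} then considered sequences $(M_i,g^i)$ of \emph{almost}
K\"ahler-Einstein Fano manifolds and of \emph{almost} K\"ahler-Ricci solitons. By
definition, each member of such a sequence has $\omega\in2\pi c_1(M)$ and satisfies
\begin{equation}\label{almost}
\Ric(g)+L_Xg\ge-\Lambda^2g,\qquad |X|_g\le B,\qquad \diam(M,g)\le D,
\end{equation}
with $\Lambda,B,D$ independent of $i$. Here $X$ is a holomorphic vector field whose
imaginary part is Killing, and $X=0$ in the almost K\"ahler-Einstein case. The definitions
\cite[Section 3 and Definition 7.3]{JWZ} contain further conditions on the curvature and
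on the Ricci flow starting from $g^i$, which we shall not need.

The purpose of this paper is to give a direct proof of their main result
\cite[Theorem 1.3]{JWZ}, in the following form.

\begin{theo}\label{main}
Let $\{(M_i,g^i)\}$ be a sequence of $n$-dimensional almost K\"ahler-Einstein Fano
manifolds, or of Fano manifolds with almost K\"ahler-Ricci solitons. There are an integer
$l_0>0$ and a constant $c>0$, depending only on $n,\Lambda,B,D$, such that
\[
\rho_{ll_0}(M_i,g^i)\ge c\,l^n\qquad\text{for all $i$ and all integers } l\ge1.
\]
\end{theo}

We deduce it from a statement which is stable under rescaling.

\begin{theo}\label{general}
Let $(M,g,L,h)$ be as above, and let $\phi$ be a smooth real function whose Hessian is
invariant under the complex structure $J$. Suppose that for some $A\ge1$,
\begin{align}
&\Ric_\phi:=\Ric+\nabla^2\phi\ge-Ag,\qquad |\phi|\le A,\qquad|\nabla\phi|\le A,
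\label{curv}\\
&\vol B_y(r)\ge A^{-1}r^{2n}\qquad\text{for all } y\in M,\ 0<r\le1.\label{vol}
\end{align}
Then there are an integer $l_0>0$ and a constant $c>0$, depending only on $n$ and $A$,
such that $\rho_{ll_0}\ge c\,l^n$ on $M$ for all $l\ge1$.
\end{theo}

For $\phi=0$ this is a theorem of Liu-Sz\'ekelyhidi \cite{LS}, in the sharpened form due
to K. Zhang \cite{Zh}. These two papers are the closest earlier work, and \cite{LS}
already contains the almost K\"ahler-Einstein case of Theorem \ref{main}. Under a Ricci
lower bound the Fano case had been settled by Chen-Wang \cite{CW}, and \cite{Zh} also has
the factor $l^n$ for exact solitons.

The proofs in \cite{DS,T2,JWZ,LS}, and the recent extension to singular spaces in
\cite{GSS}, share one plan. One passes to a tangent cone of a Gromov-Hausdorff limit by
Cheeger-Colding theory, proves a regularity theorem away from the singular set, cuts this
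set off, removes the holonomy of $L$ on the remainder, and transplants a Gaussian section
back to the manifold. In \cite{JWZ} and \cite{LS} the regularity theorem rests on the
Ricci flow and pseudolocality. Our proof has none of these steps. It works on one smooth
manifold, and apart from textbook facts it uses only the Laplacian comparison theorem, the
Li-Yau inequality and H\"ormander's estimate.

The idea is as follows. Let $H$ be the scalar heat kernel with pole $x$, and let $u$ be
the heat kernel of the connection Laplacian of $L$ with the same pole. On $\mathbb C^n$,
Mehler's formula for $u$ shows that
\begin{equation}\label{mehler}
(1-e^{-2t})\,\partial u+(e^{2t}-1)\,\db u=2t\,u\,d\log H .
\end{equation}
Since $\log H$ is real, this gives $|\db u|=e^{-2t}|\partial u|$, so $u$ soon becomes
nearly holomorphic. Our main observation is that on any $M$ the difference of the two
sides of \eqref{mehler} solves a heat equation, whose source is controlled by
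$g+2t\nabla^2\log H$. This tensor is small at a suitable scale, because the entropy of $H$
is bounded. It remains to know that $u$ is not itself small. This can fail for $L$, but it
holds for a bounded power of $L$. Indeed the heat kernels of the powers of $L$ are the
Fourier modes of the heat kernel of the unit circle bundle, and the latter, living in one
more dimension, is too large to consist of its zero mode alone.

Several ingredients are borrowed. The entropy computation in Section 2 is Ni's
\cite{Ni}, modeled on Perelman's, and its use to detect almost conical scales is familiar
from \cite{CJN}. The relation between heat kernels and Bergman kernels on a fixed manifold
goes back at least to Bouche \cite{Bo}, and the Fourier decomposition on the circle bundle
is used for such asymptotics in \cite{MMZ}. Correcting an approximate section by
H\"ormander's estimate is the method of \cite{T1,DS}, and the last step, taking powers and
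rescaling, is as in \cite{DS,Zh}. To our knowledge, the approximate form of
\eqref{mehler} and the use of the circle bundle in place of the holonomy argument are new.

The paper is organized as follows. Section 2 chooses the scale and Section 3 chooses the
power of $L$. In Section 4 we prove the approximate form of \eqref{mehler}, and in Section
5 we obtain from it a holomorphic section which is large at $x$. The two theorems are
proved in Section 6.

\section{Estimates from the scalar heat kernel}

We first work on a closed connected Riemannian manifold $(Y,g)$ of real dimension $m$,
with a function $\phi$ satisfying \eqref{curv}. Put $d\mu=e^{-\phi}\dv_g$ and
$\Delta_\phi=\Delta-\nabla_{\nabla\phi}$, where $\Delta=\sum_a\nabla_a\nabla_a$ in a real
orthonormal frame. From now on integrals and $L^p$-norms are taken with respect to $\mu$
unless another measure is shown. The letters $C,c$ denote positive constants which depend
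only on the dimension and $A$, and may change from line to line.

Fix $x\in Y$. Let $H=H_t=H(t,x,\cdot)$ be the heat kernel of $\Delta_\phi$, so that
$\int H=1$, and set
\[
f=\log H,\qquad S(t)=-\int fH,\qquad I(t)=\int|\nabla f|^2H=-\int(\Delta_\phi f)H .
\]
Then $(\partial_t-\Delta_\phi)f=|\nabla f|^2$ and $S'=I$.

We quote two standard results. The first is the Laplacian comparison theorem
\cite[Theorem 1.1(a)]{WW}. Under \eqref{curv}, the distance $r$ from any point satisfies
\begin{equation}\label{laplace}
\Delta_\phi r\le\frac{m-1}{r}+C
\end{equation}
away from the cut locus, and hence as a distribution. Writing
$d\mu=\mathcal J\,dr\,d\vartheta$ in polar coordinates, this says that
$r^{1-m}e^{-Cr}\mathcal J$ is nonincreasing in $r$. The second is the Li-Yau inequality
\cite{LY}, in its weighted form \cite{BQ,Li}. If
$\Ric_\phi-d\phi\otimes d\phi\ge-Kg$, which holds here with $K=A+A^2$, then
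\begin{equation}\label{liyau}
|\nabla f|^2-2\partial_tf\le C(m,K)(1+t^{-1})\qquad\text{for all } t>0 .
\end{equation}

\begin{lem}\label{scalar}
Under \eqref{curv} the following hold.
\begin{itemize}
\item[i)] $I(t)\le C(1+t^{-1})$ for all $t>0$.
\item[ii)] $S(t)\le\frac m2\log t+C$ and $H(t,x,x)\ge c\,t^{-m/2}$ for $t\le1$.
\item[iii)] If also $\vol B_y(r)\ge A^{-1}r^m$ for all $y$ and $r\le1$, then
$H_t\le C(1+t^{-m/2})$ for all $t>0$. In particular $S(t)\ge\frac m2\log t-C$ for $t\le1$.
\end{itemize}
\end{lem}

\begin{proof}
For i), integrate \eqref{liyau} against $H$ and use $\int(\partial_tf)H=0$.

For ii), let $r=d(x,\cdot)$ and $t\le1$. By \eqref{laplace},
$\Delta_\phi r^2\le C(1+r^2)$, so $\int r^2H_t\le Ct$. Also
$\mathcal J\le Cr^{m-1}e^{Cr}$, so $\int e^{-r^2/t}\le Ct^{m/2}$. Jensen's inequality for
the probability measure $H_t\,d\mu$ gives
\[
S(t)\le\frac1t\int r^2H_t+\log\int e^{-r^2/t}\le\frac m2\log t+C,
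\qquad H(2t,x,x)=\int H_t^2\ge e^{-S(t)} .
\]

For iii), let $t\le1$ and $z\in B_y(\sqrt t)$. Integrating \eqref{liyau} along a minimal
geodesic from $y$ to $z$, parametrized by $[t,2t]$, we get $H_t(y)\le CH_{2t}(z)$.
Averaging over $z$ gives $H_t(y)\le Ct^{-m/2}$. For $t\ge1$ use the maximum principle.
\end{proof}

Let $\cK(n,A)$ be the class of all $\cM=(M,g,L,h,\phi)$ satisfying the hypotheses of
Theorem \ref{general}. For an integer $k\ge1$ put
\[
\cM_k=(M,kg,L^k,h^k,\phi).
\]
Then $\cM_k\in\cK(n,A)$, and on $\cM_k$ the constants in the bounds for $\Ric_\phi$ and
$|\nabla\phi|$ improve to $A/k$ and $A/\sqrt k$. Given $x\in M$, define
\[
E=g+2t\nabla^2f,\qquad \cE(\cM,T)=\int_0^T\!\!\int|E|^2H\,dt .
\]
The scalar heat kernel of $\cM_k$ is $k^{-n}H_{t/k}$. Therefore
\begin{equation}\label{scaling}
\cE(\cM_k,T)=k\,\cE(\cM,T/k).
\end{equation}

\begin{prop}\label{scale}
Let $\cM\in\cK(n,A)$, $x\in M$ and $0<\epsilon<1$. There is an integer $j$ with
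$\epsilon^{-2}\le j\le(n+1)\epsilon^{-2}e^{1/\epsilon}$ such that
\[
\cE(\cM_{jk},n)\le Ck\epsilon\qquad\text{for all } k\ge1 .
\]
\end{prop}

\begin{proof}
Bochner's formula gives
\[
(\partial_t-\Delta_\phi)(|\nabla f|^2H)
=-2\big(|\nabla^2f|^2+\Ric_\phi(\nabla f,\nabla f)\big)H ,
\]
so $\int|\nabla^2f|^2H\le-\frac12I'+AI$. Moreover
$\int(\Delta f)H=-I+\int\langle\nabla\phi,\nabla f\rangle H\le-I+A\sqrt I$.
Now $|E|^2=2n+4t\Delta f+4t^2|\nabla^2f|^2$. Using Lemma \ref{scalar} i), we find for
$t\le1$ that
\[
\int|E|^2H\le2n-2(t^2I)'+4At^2I+4At\sqrt I\le2n-2(t^2I)'+C\sqrt t .
\]
Since $t^2I\to0$ as $t\to0$, it follows that
\begin{equation}\label{deficit}
\cE(\cM,\tau)\le2\tau\big(n-\tau I(\tau)\big)+C\tau^{3/2}\qquad\text{for }\tau\le1 .
\end{equation}

By Lemma \ref{scalar} ii) and iii), $|n\log t-S(t)|\le C$ on $(0,1]$. The derivative of
$n\log t-S(t)$ with respect to $\log t$ is $n-tI(t)$. So the mean value theorem gives
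$\tau\in[\epsilon^2e^{-1/\epsilon},\epsilon^2]$ with $n-\tau I(\tau)\le C\epsilon$, and
then $\cE(\cM,\tau)\le C\epsilon\tau$ by \eqref{deficit}. Take $j=\lceil n/\tau\rceil$,
so that $n\le j\tau\le n+1$. By \eqref{scaling},
$\cE(\cM_{jk},n)\le jk\,\cE(\cM,\tau)\le Ck\epsilon$.
\end{proof}

\section{Estimates for the heat kernel of the line bundle}

Let $\cM\in\cK(n,A)$. We write $\nabla=\partial+\db$ for the Chern connection of $L$. On
$L$-valued tensors, $\Delta_\phi=\Delta-\nabla_{\nabla\phi}$ equals $-\nabla^*\nabla$,
where the adjoint is taken in $L^2(\mu)$. Our convention is
$\omega_{ab}=g(Je_a,e_b)$ in a real orthonormal frame, so that
\begin{equation}\label{curvature}
\nabla_a\nabla_bv-\nabla_b\nabla_av=-\sqrt{-1}\,\omega_{ab}\,v
\end{equation}
for sections $v$ of $L$. On $1$-forms define
\[
(Q\alpha)_b=\sqrt{-1}\sum_a\omega_{ab}\,\alpha_a,\qquad
\cD=\partial_t-\Delta_\phi+\Ric_\phi .
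\]
The endomorphism $Q$ is $+1$ on $(1,0)$-forms and $-1$ on $(0,1)$-forms. It is parallel
and $\Ric_\phi$ is $J$-invariant, so $Q$ commutes with $\cD$.

We shall use Kato's inequality in the following form. If $\Ric_\phi\ge-ag$ with $a\ge0$,
then for time-dependent sections $v$ and $L$-valued $1$-forms $w$,
\begin{equation}\label{kato}
(\partial_t-\Delta_\phi)|v|\le|(\partial_t-\Delta_\phi)v|,\qquad
(\partial_t-\Delta_\phi)|w|\le a|w|+|\cD w|
\end{equation}
as distributions. To see this, differentiate $(|w|^2+\varepsilon^2)^{1/2}$ and let
$\varepsilon\to0$, and likewise for $v$.

Fix $x\in M$ and a unit vector $e\in L_x$. Let $u=u_t$ be the section of $L$ which solves
\[
\partial_tu=\Delta_\phi u,\qquad u_t\to e\,\delta_x\quad\text{as } t\to0 .
\]
By \eqref{kato} and the maximum principle,
\begin{equation}\label{domination}
|u_t|\le H_t .
\end{equation}

\begin{lem}\label{basic}
We have
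\begin{equation}\label{evolution}
\cD\nabla u=2Q\nabla u-u\,Qd\phi .
\end{equation}
Moreover, with $\xi=\nabla u-u\,df$,
\begin{equation}\label{bounds}
\int_0^n\!\!\int\frac{|\xi|^2}{H}\,dt\le\frac12,\qquad
\int_0^n\big(\|\nabla u\|_1+\|u\,df\|_1\big)dt\le C,\qquad
\|\nabla u_n\|_\infty\le C .
\end{equation}
\end{lem}

\begin{proof}
Commuting derivatives by \eqref{curvature} and using $\nabla\omega=0$, we get
\begin{align*}
\Delta\nabla u&=\nabla\Delta u+\Ric(\nabla u)-2Q\nabla u,\\
\nabla_{\nabla\phi}\nabla u&=\nabla(\nabla_{\nabla\phi}u)-\nabla^2\phi(\nabla u)-u\,Qd\phi .
\end{align*}
Subtracting these gives \eqref{evolution}.

Let $v=u/H$. Then $\xi=H\nabla v$ and $\partial_tv=\Delta_\phi v+2\nabla_{\nabla f}v$, so
\[
(\partial_t-\Delta_\phi)(H|v|^2)=-2H|\nabla v|^2=-2|\xi|^2/H .
\]
Since $0\le\int H|v|^2\le1$ by \eqref{domination}, the first bound in \eqref{bounds}
follows. The second follows from the first and Lemma \ref{scalar} i), because
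$\|\xi\|_1^2\le\int|\xi|^2/H$ and $\|u\,df\|_1^2\le I$.

Finally, by \eqref{kato} and \eqref{evolution}, the function $F=|\nabla u|+|u|$ satisfies
$(\partial_t-\Delta_\phi)F\le CF$. Lemma \ref{scalar} iii) then gives
$\|F_n\|_\infty\le C\|F_t\|_1$ for $0<t\le\frac12$. Averaging over $t$ proves the third
bound.
\end{proof}

Next we show that $u$ has a definite size once $L$ is replaced by a suitable power.

\begin{prop}\label{power}
There are an integer $N$ and a constant $c_0>0$, depending only on $n$ and $A$, with the
following property. For every $\cM\in\cK(n,A)$ and $x\in M$ there is $k\in\{1,\dots,N\}$
such that the section $u$ associated with $(\cM_k,x)$ satisfies $\|u_n\|_2^2\ge c_0$.
\end{prop}

\begin{proof}
For $k\in\mathbb Z$, let $\kappa_k(t)$ be the value at $(x,x)$ of the heat kernel of
$\Delta_\phi$ on $L^k$, for the unscaled metric $g$. In terms of an orthonormal basis of
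eigensections,
\[
\kappa_k(t)=\sum_\nu e^{-\lambda_{k,\nu}t}\,|\psi_{k,\nu}(x)|^2,\qquad\lambda_{k,\nu}\ge0 .
\]
Thus $\kappa_k$ is nonincreasing and log-convex, and $\kappa_{-k}=\kappa_k$ by complex
conjugation. The bound \eqref{domination} holds for every $L^k$, so Lemma \ref{scalar} iii)
gives
\begin{equation}\label{upper}
\kappa_k(t)\le H(t,x,x)\le C_1t^{-n}\qquad\text{for } t\le1,\ k\in\mathbb Z .
\end{equation}

Let $\pi:P\to M$ be the unit circle bundle of $L$. Let $Z$ generate the action of
$\mathbb R/2\pi\mathbb Z$, and let $\eta$ be the connection form, so that $\eta(Z)=1$ and
$d\eta=\pm\pi^*\omega$. Give $P$ the metric $\tilde g=\pi^*g+\eta\otimes\eta$ and the
weight $\phi\circ\pi$. Since $\omega$ is parallel, O'Neill's formulas
\cite[Chapter 9]{Be} give, for horizontal $U$,
\begin{gather*}
\widetilde\Ric_\phi(U,U)=\Ric_\phi(U,U)-\tfrac12|U|^2,\qquad
\widetilde\Ric_\phi(Z,Z)=\tfrac n2,\\
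\widetilde\Ric_\phi(U,Z)=\pm\tfrac12\,d\phi(JU).
\end{gather*}
Hence $P$ satisfies \eqref{curv} with $2A$ in place of $A$.

The $k$-th Fourier mode of a function on $P$ is a section of $L^k$, and on this mode the
weighted Laplacian of $P$ acts as $\Delta_\phi-k^2$. So for $p\in\pi^{-1}(x)$ the heat
kernel $\tilde H$ of $P$ satisfies
\begin{equation}\label{lower}
\sum_{k\in\mathbb Z}e^{-k^2t}\kappa_k(t)=2\pi\tilde H(t,p,p)\ge c_1t^{-n-\frac12}
\qquad\text{for } t\le1,
\end{equation}
where we applied Lemma \ref{scalar} ii) in dimension $2n+1$.

Fix $t_0\le1$ with $c_1t_0^{-1/2}\ge3C_1$, and then fix $N$ with
$\sum_{|k|>N}e^{-k^2t_0}\le1$. At $t=t_0$ the sum in \eqref{lower} is at least
$3C_1t_0^{-n}$. By \eqref{upper}, the terms with $k=0$ or $|k|>N$ contribute at most
$2C_1t_0^{-n}$. Thus for some $k\in\{1,\dots,N\}$,
\[
\kappa_k(t_0)\ge\frac{C_1t_0^{-n}}{2N}\ge\frac{\kappa_k(t_0/2)}{2^{n+1}N}.
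\]
By log-convexity, $\kappa_k(2n)\ge(2^{n+1}N)^{-4n/t_0}\kappa_k(t_0)\ge c$. On $\cM_k$,
the semigroup property and scaling now give
\[
\|u_n\|_2^2=k^{-n}\kappa_k(2n/k)\ge N^{-n}\kappa_k(2n)\ge N^{-n}c .\qedhere
\]
\end{proof}

\section{Construction of approximately holomorphic sections}

In this section and the next we assume that $\cM\in\cK(n,A)$ and $x\in M$ satisfy
\begin{equation}\label{small}
\Ric_\phi\ge-\delta g,\qquad|\nabla\phi|\le\delta,\qquad\cE(\cM,n)\le\delta^2
\end{equation}
for some $0<\delta\le\frac12$. The constants $C$ do not depend on $\delta$. We first show
that \eqref{mehler} holds up to a small error.

\begin{lem}\label{key}
The $L$-valued $1$-form
\[
w=(1-e^{-2t})\,\partial u+(e^{2t}-1)\,\db u-2t\,u\,df
\]
satisfies $\|w_n\|_1\le C\delta$.
\end{lem}

\begin{proof}
Write $w=\Phi\nabla u-2t\,u\,df$, where $\Phi=Q(1-e^{-2tQ})$. The endomorphism $\Phi$
solves $\Phi'+2\Phi Q=2$, and $Q$ commutes with $\cD$. So by \eqref{evolution},
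\begin{equation}\label{first}
\cD(\Phi\nabla u)=2\nabla u-u\,\Phi Qd\phi .
\end{equation}
On the other hand, Bochner's formula gives
$\cD\,df=d|\nabla f|^2=2\nabla^2f(df)$. By the product rule,
\[
\cD(u\,df)=2u\,\nabla^2f(df)-2\nabla^2f(\nabla u)=-2\nabla^2f(\xi).
\]
Since $2t\nabla^2f=E-g$ and $\xi+u\,df=\nabla u$, it follows that
\begin{equation}\label{second}
\cD(2t\,u\,df)=2u\,df+2\xi-2E(\xi)=2\nabla u-2E(\xi).
\end{equation}
The main terms in \eqref{first} and \eqref{second} cancel, and we are left with
\[
\cD w=2E(\xi)-u\,\Phi Qd\phi .
\]

We integrate \eqref{kato} over $M$ and use $\|u\|_1\le1$. For $0<\tau<n$ this gives
\[
\|w_n\|_1\le e^{n\delta}\Big(\|w_\tau\|_1+2\int_0^n\!\!\int|E||\xi|\,dt+C\delta\Big).
\]
By the Cauchy-Schwarz inequality, \eqref{small} and \eqref{bounds},
\[
\int_0^n\!\!\int|E||\xi|\,dt\le
\cE(\cM,n)^{1/2}\Big(\int_0^n\!\!\int\frac{|\xi|^2}{H}\,dt\Big)^{1/2}\le\delta .
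\]
Finally, $\|w_\tau\|_1/\tau\le C(\|\nabla u_\tau\|_1+\|u_\tau\,df\|_1)$, which is
integrable on $(0,n)$ by \eqref{bounds}. Hence $\liminf_{\tau\to0}\|w_\tau\|_1=0$, and the
lemma follows.
\end{proof}

Let $(\cdot,\cdot)$ be the inner product of $L^2(\mu)$. By \eqref{curvature}, every section
$v$ of $L$ satisfies
\begin{equation}\label{div}
\sum_b\nabla_b(Q\nabla v)_b
=\frac{\sqrt{-1}}2\sum_{a,b}\omega_{ab}\,[\nabla_b,\nabla_a]v=-nv .
\end{equation}
Pairing this with a section $s$ and integrating by parts, we obtain
\begin{equation}\label{parts}
\big|(\partial v,\partial s)-(\db v,\db s)-n(v,s)\big|\le\delta\,\|\nabla v\|_1\|s\|_\infty ,
\end{equation}
where the error comes from differentiating the weight $e^{-\phi}$.

\begin{prop}\label{approx}
Under \eqref{small}, $\ \|\db u_n\|_2^2\le\frac14\|u_n\|_2^2+C\delta$.
\end{prop}

\begin{proof}
We work at time $t=n$. Since $f$ is real, $|u\,\db f|=|u\,\partial f|$. Comparing the
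$(0,1)$-part and the $(1,0)$-part of $w$, we get
\[
(e^{2n}-1)|\db u|\le2n|u\,\partial f|+|w|\le(1-e^{-2n})|\partial u|+2|w| .
\]
Thus $e^{2n}|\db u|\le|\partial u|+4|w|$. Multiply by $2|\db u|$ and integrate. By Lemma
\ref{key} and the bound on $\|\nabla u_n\|_\infty$,
\[
2e^{2n}\|\db u\|_2^2\le\|\db u\|_2^2+\|\partial u\|_2^2+C\delta .
\]
Now $\|u\|_\infty\le C$, and $\|\nabla u\|_1\le C$ at $t=n$, since the inequality
$(\partial_t-\Delta_\phi)F\le CF$ in the proof of Lemma \ref{basic} also gives
$\|F_n\|_1\le C\|F_t\|_1$ for $t\le n$. So \eqref{parts} with $v=s=u$ yields
$\|\partial u\|_2^2\le\|\db u\|_2^2+n\|u\|_2^2+C\delta$. Therefore
\[
2(e^{2n}-1)\|\db u\|_2^2\le n\|u\|_2^2+C\delta ,
\]
and we conclude because $e^{2n}-1\ge2n$.
\end{proof}

\section{The $\db$-equation and peak sections}

We recall H\"ormander's estimate \cite[Chapter VIII, Theorem 6.1]{De}. Suppose that
$\omega+\sqrt{-1}\partial\db\phi+\Ric(\omega)\ge a\,\omega$ with $a>0$. Then for every
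$\db$-closed $L$-valued $(0,1)$-form $\beta$ there is a section $\sigma$ with
$\db\sigma=\beta$ and $\|\sigma\|_2^2\le a^{-1}\|\beta\|_2^2$. Under \eqref{small} we may
take $a=\frac12$.

\begin{prop}\label{peak}
Assume \eqref{small}, and let $s$ be the orthogonal projection of $u_n$ to $H^0(M,L)$ in
$L^2(\mu)$. Then
\[
\|s\|_2+\|s\|_\infty\le C\qquad\text{and}\qquad|s(x)|\ge\tfrac12\|u_n\|_2^2-C\delta .
\]
\end{prop}

\begin{proof}
We have $\|s\|_2^2\le\|u_n\|_2^2\le\int H_n^2\le C$. Since $s$ is holomorphic,
\eqref{div} reads $\Delta s=-ns$. Hence
\[
\Delta_\phi|s|^2\ge2|\nabla s|^2-2n|s|^2-2\delta|s||\nabla s|\ge-(2n+1)|s|^2 .
\]
By the maximum principle and Lemma \ref{scalar} iii),
$|s(y)|^2\le e^{2n+1}\int H(1,y,\cdot)|s|^2\le C$ for every $y$.

The section $u_n-s$ is the solution of $\db\sigma=\db u_n$ of least norm. So H\"ormander's
estimate and Proposition \ref{approx} give
$\|u_n-s\|_2^2\le\frac12\|u_n\|_2^2+C\delta$, that is,
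\begin{equation}\label{half}
\|s\|_2^2\ge\tfrac12\|u_n\|_2^2-C\delta .
\end{equation}

To evaluate $s$ at $x$, put $G(t)=(u_t,s)$. Then $G(0^+)=\langle e,s(x)\rangle$ and
$G(n)=\|s\|_2^2$. Since $\db s=0$, we have
$G'=-(\nabla u,\nabla s)=-(\partial u,\partial s)$, and \eqref{parts} gives
\[
|G'+nG|\le C\delta\,\|\nabla u_t\|_1 .
\]
Integrating $(e^{nt}G)'$ over $(0,n)$ and using \eqref{bounds}, we find
\[
|s(x)|\ge e^{n^2}\|s\|_2^2-C\delta\ge\|s\|_2^2-C\delta .
\]
Together with \eqref{half}, this proves the proposition.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\cM\in\cK(n,A)$ and $x\in M$, and let $N$ and $c_0$ be the constants of Proposition
\ref{power}. For $0<\epsilon<1$, choose $j$ by Proposition \ref{scale}. Then choose
$k\le N$ by applying Proposition \ref{power} to $\cM_j$, and put $q=jk$. On $\cM_q$ we have
$\|u_n\|_2^2\ge c_0$. Since $q\ge\epsilon^{-2}$ and $\cE(\cM_q,n)\le CN\epsilon$, the
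inequalities \eqref{small} hold on $\cM_q$ with $\delta=C\sqrt\epsilon$.

Now fix $\epsilon=\epsilon(n,A)$ so small that $\delta\le\frac12$ and the error term
$C\delta$ in Proposition \ref{peak} is at most $c_0/4$. Then
\[
q\le q_0:=\big\lceil N(n+1)\epsilon^{-2}e^{1/\epsilon}\big\rceil ,
\]
and Proposition \ref{peak} provides $s\in H^0(M,L^q)$ with
\[
|s(x)|\ge c_0/4,\qquad\sup_M|s|\le C,\qquad\int_M|s|^2\,\dv_g\le C .
\]
The integer $q$ depends on $x$, but it divides $l_0=q_0!$. Using $s^{l_0/q}$ in
\eqref{bergman}, we obtain $\rho_{l_0}(x)\ge c$ with $c=c(n,A)>0$.

This holds for every member of $\cK(n,A)$, and in particular for $\cM_l$. The function
$\rho_{l_0}$ of $\cM_l$ is $l^{-n}$ times the function $\rho_{ll_0}$ of $\cM$. Hence
$\rho_{ll_0}\ge c\,l^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(M,g,X)$ be a member of the sequence, and let $L=K_M^{-1}$. We check the hypotheses
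of Theorem \ref{general} using only \eqref{almost}.

Since $H^{0,1}(M)=0$, we can write $i_X\omega=\sqrt{-1}\,\db\phi$, and then
$L_X\omega=\sqrt{-1}\partial\db\phi$. As ${\rm Im}\,X$ preserves $\omega$, the function
${\rm Im}\,\phi$ is constant. So we may take $\phi$ to be real and to vanish at some point.
In the almost K\"ahler-Einstein case, $\phi=0$. Because $X$ is holomorphic,
$\nabla^2\phi$ is $J$-invariant, and it is the symmetric tensor associated with
$L_X\omega$, which is written $L_Xg$ in \eqref{almost}.\footnote{With another sign or
normalization for $L_Xg$, replace $\phi$ by the corresponding constant multiple.} Thus
\[
\Ric_\phi\ge-\Lambda^2g,\qquad|\nabla\phi|\le2B,\qquad|\phi|\le2BD ,
\]
which is \eqref{curv}.

Next, $c_1(M)^n$ is a positive integer, so $\vol(M,g)\ge(2\pi)^n/n!$. By \eqref{laplace},
the ratio of $\mu(B_y(r))$ to $\int_0^r\tau^{2n-1}e^{C\tau}d\tau$ is nonincreasing in $r$.
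Comparing $r\le1$ with $r=D+1$, where the ball is all of $M$, we obtain \eqref{vol} with a
constant depending only on $n,\Lambda,B,D$. Theorem \ref{general} now applies, with $A$
independent of $i$.
\end{proof}

\end{document}
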